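\documentclass[a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amssymb,amsmath,mathtools}
\usepackage{enumitem}
\setlist[enumerate]{font=\textup}
\usepackage[hidelinks]{hyperref}

\newtheorem{introthm}{Theorem}
\newtheorem{introqst}[introthm]{Question}
\newtheorem{introcor}[introthm]{Corollary}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{nota}{Notation}
\theoremstyle{remark}
\newtheorem{ex}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb N}
\newcommand{\CC}{\mathbb C}
\newcommand{\DD}{\mathbb D}
\newcommand{\Finf}{\mathbb F_\infty}
\newcommand{\cs}{\mathrm C^*}
\newcommand{\E}{\mathbf E}
\newcommand{\HH}{\mathcal H}
\newcommand{\id}{\mathrm{id}}
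\newcommand{\defeq}{\vcentcolon=}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\diag}{diag}
\DeclarePairedDelimiter{\norm}{\lVert}{\rVert}

\title{Banach spaces and operators with prescribed direct sums}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Every countable conical commutative monoid is realised, together with its algebraic preorder, by separable uniformly convex Banach spaces under direct sum. In particular, there is a Banach space $X$ with $X^2\cong X^3$ and $X\not\cong X^2$, which settles the square--cube problem. The same monoids are realised by subnormal operators up to similarity, so Kaplansky's first two test problems have negative answers for similarity of Hilbert space operators. We embed the monoid into the type semigroup of an action of a free group, and prove that it survives the passage to the crossed product, and from there to spaces and operators.
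\end{abstract}

\maketitle

\section{Introduction}

Two Banach spaces $X$ and $Y$ can be added, by forming $X\oplus Y$, and they can be compared, by asking whether $X$ is isomorphic to a complemented subspace of $Y$. The isomorphism classes of separable Banach spaces thus form a commutative monoid, whose algebraic preorder is complementation. This monoid is a \emph{cone}: a sum vanishes only if both summands do. We are interested in whether it obeys any other law.

The powers $X^n=X\oplus\dots\oplus X$ of one space are the first test case. Bessaga and Pe\l czy\'nski \cite{BeP} observed that the James space is not isomorphic to its square. Gowers \cite{Gow} solved the Schroeder--Bernstein problem with a space that is isomorphic to its cube but not to its square. Gowers and Maurey \cite{GM97} then obtained, for each $k$, a space with $X^i\cong X^j$ exactly when $i\equiv j$ modulo $k$. In all the examples known to us, the sequence $X,X^2,X^3,\dots$ either has no repetitions or is periodic from its first term. The simplest other pattern is the subject of the \emph{square--cube problem}, which we know from Galego's work on extensions of Pe\l czy\'nski's decomposition method (see \cite{Gal} for that circle of questions).

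\begin{introqst}\label{qst:square}
If $X$ is a Banach space with $X^2\cong X^3$, must $X$ be isomorphic to $X^2$?
\end{introqst}

Gowers and Maurey tell the powers of their spaces apart by $K$-theory. This cannot work for Question~\ref{qst:square}, since $X^2\cong X^3$ forces the class of $X$ to vanish in $K_0$ of its algebra of operators. A counterexample has to be detected by an invariant without cancellation.

Type semigroups of group actions are invariants of this kind. Boldrini and Prasad \cite{BP} recently found minimal actions without dynamical comparison by working backwards from the invariant. They choose a cone with the desired defect, enlarge it to a refinement cone, and realise the latter as the type semigroup of an action of the free group $\Finf$. We follow their strategy and carry the cone further, from the dynamical system to a family of Banach spaces. It turns out that every countable cone can be obtained.

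\begin{introthm}\label{thm:banach}
Let $M$ be a countable cone. There are separable uniformly convex complex Banach spaces $X_a$, for $a\in M$, such that for all $a,b\in M$:
\begin{enumerate}
\item $X_a\oplus X_b\cong X_{a+b}$;
\item $X_a\cong X_b$ if and only if $a=b$;
\item $X_a$ is isomorphic to a complemented subspace of $X_b$ if and only if $a\leq b$.
\end{enumerate}
\end{introthm}

Any commutative semigroup becomes a cone when a new zero is adjoined. Theorem~\ref{thm:banach} therefore contains the Banach space analogue of Ketonen's theorem \cite{Ket}, by which every countable commutative semigroup is represented by countable Boolean algebras. It also shows that an implication between isomorphisms of finite direct sums is valid for Banach spaces only if it is valid in every cone. For cyclic monoids we obtain the following; the case $(m,n)=(2,3)$ answers Question~\ref{qst:square} in the negative.

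\begin{introcor}\label{cor:powers}
Let $1\leq m<n$. There is a separable uniformly convex Banach space $X$ such that, for $i<j$, we have $X^i\cong X^j$ if and only if $i\geq m$ and $n-m$ divides $j-i$.
\end{introcor}

Questions of this type go back to Kaplansky's test problems for abelian groups \cite{Kap}. Kadison and Singer \cite{KS} answered them affirmatively for unitary equivalence of operators; see also \cite{Azo}. For similarity, we know only of partial results on the second problem, such as those in \cite{MRTZ}.

\begin{introqst}\label{qst:kaplansky}
If $S$ and $T$ are Hilbert space operators and $S\oplus S$ is similar to $T\oplus T$, must $S$ be similar to $T$?
\end{introqst}

The same construction answers this in the negative, and again every countable cone occurs.

\begin{introthm}\label{thm:operators}
Let $M$ be a countable cone. There are subnormal contractions $T_a$, for $a\in M$, on separable Hilbert spaces such that for all $a,b\in M$:
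\begin{enumerate}
\item $T_a\oplus T_b$ is similar to $T_{a+b}$;
\item $T_a$ is similar to $T_b$ if and only if $a=b$;
\item $T_a\oplus T$ is similar to $T_b$ for some operator $T$ if and only if $a\leq b$.
\end{enumerate}
\end{introthm}

Theorem~\ref{thm:banach} is proved in four stages. First, we embed $M$ into the type semigroup of an action of $\Finf$. This stage is taken from \cite{BP}, which builds on work of Wehrung \cite{Weh98,Weh17}. Second, we prove that an invertible matrix over the full crossed product can be converted into an equidecomposition; here it matters that the group is free. Third, we encode projections in the crossed product as Hilbert spaces with a sequence of distinguished subspaces. Finally, we tensor these systems with a hereditarily indecomposable space, and use a generic partition of its basis to make the distinguished subspaces visible to every operator. For Theorem~\ref{thm:operators} only the last stage changes: the subspaces are marked by arcs of the unit circle instead.

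Several other ideas are borrowed. The algebraic prototype of the second stage is Bergman's theorem on universal isomorphisms between projective modules \cite{Ber}; see \cite{AG,AE} for its connections with $\cs$-algebras and type semigroups, and \cite{Ror} for a different, cohomological, source of pathological projections. Our proof of that stage combines a separation argument of a kind familiar from robust control and noncommutative positivity \cite{MT,McC} with a linearisation and a homotopy in the spirit of Atiyah and Bott \cite{AB}. The last two stages are modelled on the realisations of rings as endomorphism rings by Corner \cite{Cor} and Brenner \cite{Bre}. Baire category on the subsequences of a basis is a technique of Ferenczi and Rosendal \cite{FR}.\medbreak

\noindent\textit{AI statement.} This manuscript, including its proofs, was produced by a language model.

\section{Preliminaries}

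This section fixes terminology and states the results that we use without proof. Scalars are complex, operators are bounded, subspaces are closed, and $\N=\{0,1,2,\dots\}$.

\subsection{Cones and their realisations}

A \emph{cone} is a commutative monoid in which $a+b=0$ forces $a=b=0$. We write $a\leq b$ if $a+c=b$ for some $c$. An \emph{order embedding} is an injective homomorphism $\iota$ such that $\iota(a)\leq\iota(b)$ implies $a\leq b$. A \emph{refinement cone} is a cone in which, whenever $a_1+a_2=b_1+b_2$, there is a $2\times2$ matrix with row sums $a_1,a_2$ and column sums $b_1,b_2$.

An object $X$ of a category is a \emph{retract} of $Y$ if there are morphisms $T\colon X\to Y$ and $T'\colon Y\to X$ with $T'T=\id$.

\begin{defn}
A family $(X_a)_{a\in M}$ of objects of an additive category \emph{realises} the cone $M$ if $X_0=0$ and, for all $a,b\in M$:
\begin{enumerate}
\item $X_a\oplus X_b\cong X_{a+b}$;
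\item $X_a\cong X_b$ only if $a=b$;
\item $X_a$ is a retract of $X_b$ only if $a\leq b$.
\end{enumerate}
\end{defn}

The converses of (2) and (3) are automatic. We move realisations between categories as follows.

\begin{defn}
An additive functor $\Phi$ \emph{admits symbols} if to every morphism $T\colon\Phi(E)\to\Phi(E')$ one can assign a morphism $\widehat T\colon E\to E'$, in such a way that $\widehat{\id}=\id$ and $\widehat{T'T}=\widehat{T'}\,\widehat T$.
\end{defn}

\begin{lem}\label{lem:transfer}
If $(E_a)_{a\in M}$ realises $M$ and $\Phi$ admits symbols, then $(\Phi(E_a))_{a\in M}$ realises $M$.
\end{lem}
\begin{proof}
An additive functor preserves finite direct sums and isomorphisms. If $T'T=\id$, then $\widehat{T'}\,\widehat T=\id$, so a retraction or an isomorphism between $\Phi(E_a)$ and $\Phi(E_b)$ gives one between $E_a$ and $E_b$.
\end{proof}

\subsection{Type semigroups}

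Let a group $G$ act on a compact metrisable zero-dimensional space $\Omega$. Two functions $e,f\in C(\Omega,\N)$ are \emph{equidecomposable} if $e=\sum_i1_{U_i}$ and $f=\sum_i1_{g_iU_i}$ for finitely many clopen sets $U_i$ and elements $g_i\in G$. The classes $[f]$ form a cone $S(G\ltimes\Omega)$, the \emph{type semigroup}.

For a function $\varphi$ on $\Omega$, set $(g\cdot\varphi)(\omega)=\varphi(g^{-1}\omega)$. The \emph{full crossed product} $C(\Omega)\rtimes G$ is the universal unital $\cs$-algebra generated by $C(\Omega)$ and a unitary representation $g\mapsto u_g$ with $u_g\varphi u_g^*=g\cdot\varphi$. It contains $C(\Omega)$ as a $\cs$-subalgebra. For $f\in C(\Omega,\N)$ and $N\geq\max f$, the projection
\[
p_f\defeq\diag\big(1_{\{f\geq1\}},\dots,1_{\{f\geq N\}}\big)\in M_N(C(\Omega))
\]
has rank $f(\omega)$ at $\omega$. The choice of $N$ will be immaterial.

\subsection{Hereditarily indecomposable spaces}

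An operator is \emph{strictly singular} if it is not bounded below on any infinite-dimensional subspace. These operators form an operator ideal. The sum of an isomorphic embedding and a strictly singular operator is bounded below on a subspace of finite codimension \cite[Section 2.c]{LT}.

An infinite-dimensional Banach space is \emph{hereditarily indecomposable} if none of its subspaces is a topological direct sum of two infinite-dimensional subspaces. This property passes to infinite-dimensional subspaces, and it excludes unconditional basic sequences.

\begin{thm}\label{thm:HI}
The following statements hold.
\begin{enumerate}
\item\label{HI1} \textup{(Ferenczi \cite{FerUC})} There is a uniformly convex complex hereditarily indecomposable space.
\item\label{HI2} \textup{(Ferenczi \cite{FerOp})} If $Y$ is a subspace of a complex hereditarily indecomposable space $Z$, then every operator $Y\to Z$ is the sum of a scalar multiple of the inclusion and a strictly singular operator.
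\item\label{HI3} \textup{(Gowers--Maurey \cite{GM93})} A hereditarily indecomposable space is not isomorphic to any of its proper subspaces.
\end{enumerate}
\end{thm}

\begin{nota}
We fix a space $Z$ as in Theorem~\ref{thm:HI}(\ref{HI1}). After passing to a subspace, we may assume that $Z$ has a Schauder basis $(z_n)_{n\in\N}$. For $I\subseteq\N$, let $Z[I]$ be the closed span of $\{z_n\colon n\in I\}$.
\end{nota}

Let $E$ be a separable Hilbert space. The \emph{Gaussian tensor product} $E\otimes_\gamma Z$ is the completion of $E\otimes Z$ in the norm
\[
\norm[\Big]{\sum_ie_i\otimes y_i}^2\defeq\mathbb E\,\norm[\Big]{\sum_i\gamma_iy_i}^2,
\]
where the $e_i$ are orthonormal and the $\gamma_i$ are independent standard complex Gaussian variables. We have $\norm{e\otimes y}=\norm e\norm y$, and every operator $S\colon E\to E'$ induces an operator $S\otimes1\colon E\otimes_\gamma Z\to E'\otimes_\gamma Z$ with
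\begin{equation}\label{eq:ideal}
\norm{S\otimes1}\leq\norm S;
\end{equation}
see \cite[Chapter 9]{HNVW}. In particular, each functional $\varphi$ on $E$ gives an operator $\varphi\otimes1$ into $Z$. The space $E\otimes_\gamma Z$ is separable. It is a subspace of a $Z$-valued $L^2$-space, and hence uniformly convex by Day's theorem \cite{Day}.

\section{Refinement cones and actions of the free group}

Here we describe the cones behind our counterexamples, and recall how an arbitrary countable cone is placed inside a type semigroup.

\begin{ex}\label{ex:cyclic}
For $1\leq m<n$, let $C_{m,n}$ be the quotient of $\N$ in which $i<j$ are identified exactly when $i\geq m$ and $n-m$ divides $j-i$. This is a cone. In $C_{2,3}$ we have $2=3$ and $1\neq2$.
\end{ex}

\begin{ex}\label{ex:late}
For $k\geq2$, let $L_k$ be the quotient of $\N^2$ in which two distinct pairs are identified exactly when their coordinates have the same sum and this sum is at least $k$. This is a cone. If $a,b$ are its two generators and $i\geq1$, then each of the conditions $ia=ib$ and $ia\leq ib$ holds exactly when $i\geq k$.
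\end{ex}

\begin{thm}\label{thm:known}
The following statements hold.
\begin{enumerate}
\item \textup{(Wehrung \cite{Weh98})} Every cone has an order embedding into a refinement cone.
\item \textup{(\cite[Theorems 5.3 and 5.5, Remark 5.4]{BP}; see also \cite[Section 4.8]{Weh17})} Let $M\neq\{0\}$ be a countable refinement cone with an element $u_0$ such that every element of $M$ lies below a multiple of $u_0$. Let $(B,\mu)$ be the Fra\"iss\'e limit of the finite Boolean algebras with a faithful $M$-valued measure of total mass $2u_0$. Then the action of $\Aut(B,\mu)$ on the Stone space $\St(B)$ has type semigroup isomorphic to $M$.
\end{enumerate}
\end{thm}

\begin{prop}\label{prop:action}
For every countable cone $M$, there are an action of $\Finf$ on a compact metrisable zero-dimensional space $\Omega$ and an order embedding $M\to S(\Finf\ltimes\Omega)$.
\end{prop}
\begin{proof}
Adjoin a new absorbing element $\infty$ to $M$. The result is a cone into which $M$ is order embedded, and we order embed it into a refinement cone $M'$. The elements $x\leq\infty$ of $M'$ form a refinement subcone, because $2\infty=\infty$. Inside this subcone, close $M\cup\{\infty\}$ in countably many steps under sums, under chosen refinement matrices, and under chosen solutions $y$ of the equations $x+y=\infty$. We obtain a countable refinement cone $M''$ in which every element lies below $\infty$. Since $M\subseteq M''\subseteq M'$, the inclusion of $M$ into $M''$ is an order embedding.

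Apply Theorem~\ref{thm:known}(2) to $M''$ with $u_0=\infty$, and put $\Omega=\St(B)$. Let the generators of $\Finf$ act as the members of a dense sequence in the Polish group $\Aut(B,\mu)$. By density, for each $g\in\Aut(B,\mu)$ and each clopen set $U$, some generator maps $U$ onto $gU$. So the two groups define the same equidecomposability relation, as in \cite[Lemma 4.7]{BP}, and $S(\Finf\ltimes\Omega)\cong M''$.
\end{proof}

\section{Crossed products}\label{sec:cp}

Taking linear combinations and limits could create equivalences that do not come from cutting and moving clopen sets. The purpose of this section is to prove that, for the full crossed product by a free group, it does not.

\begin{nota}
In this section and the next, $\Finf$ acts on a compact metrisable zero-dimensional space $\Omega$, and $A=C(\Omega)\rtimes\Finf$. The letter $s$ denotes a free generator of $\Finf$. If $p$ and $q$ are projections over $A$, a matrix $y=qyp$ is viewed as a map from the range of $p$ to the range of $q$. It is \emph{left invertible} if $y'y=p$ for some $y'=py'q$, and \emph{invertible} if in addition $yy'=q$.
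\end{nota}

\begin{thm}\label{thm:cp}
Let $e,f\in C(\Omega,\N)$ and $y\in p_fM_N(A)p_e$. If $y$ is left invertible, then $[e]\leq[f]$ in $S(\Finf\ltimes\Omega)$. If $y$ is invertible, then $[e]=[f]$.
\end{thm}

We first replace $y$ by a matrix of degree one in the generators. Separation then gives a positive definite quadratic form, and the signs in a diagonalisation of this form tell us which sets to move.

\subsection{Linearisation}

Assume that $y$ is left invertible. Left invertibility and invertibility are open conditions, so we may suppose that
\[
y=\sum_{g\in G}c_gu_gp_e,\qquad c_g\in p_fM_N(C(\Omega)),
\]
for a finite set $G\subseteq\Finf$. We enlarge $G$ so that it contains $1$ and is closed under deleting the leftmost letter of a reduced word. Number the pairs $(g,i)\in G\times\{1,\dots,N\}$ as $1,\dots,n$ in order of nondecreasing word length, giving $(1,i)$ the number $i$. Put $J=\{N+1,\dots,n\}$.

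For $t=(g,i)\in J$, write the reduced word $g$ as $s_t^{\epsilon_t}g'$, where $s_t$ is a generator and $\epsilon_t=\pm1$, and put $t^-=(g',i)$. Then $t^-<t$. Given a column $v=(v_1,\dots,v_n)$, with entries in $\CC$, in $A$ or in a Hilbert space, set
\[
(a_t,b_t)\defeq
\begin{cases}
(v_{t^-},v_t)&\text{if }\epsilon_t=1,\\
(v_t,v_{t^-})&\text{if }\epsilon_t=-1.
\end{cases}
\]
The equations $b_t=u_{s_t}a_t$, for $t\in J$, hold exactly when $v_{(g,i)}=u_gv_i$ for all $(g,i)$. Let $J_s=\{t\in J\colon s_t=s\}$, and write $a^s=(a_t)_{t\in J_s}$ and $b^s=(b_t)_{t\in J_s}$.

Let $C$ be the $N\times n$ matrix over $C(\Omega)$ whose column $(g,i)$ is the $i$th column of $c_g$. Put $p=p_e\oplus1_{n-N}$, and define
\[
\Lambda\colon pA^n\to p_fA^N\oplus A^J,\qquad\Lambda v=\big(Cv,\,(b_t-u_{s_t}a_t)_{t\in J}\big).
\]
The substitution $v\mapsto(v_1,\dots,v_N,(b_t-u_{s_t}a_t)_{t\in J})$ is triangular with invertible diagonal, so it is an automorphism of $pA^n$. In the new coordinates, $\Lambda$ has the form $\left(\begin{smallmatrix}y&*\\0&1\end{smallmatrix}\right)$. Hence $\Lambda$ is left invertible, and it is invertible if $y$ is.

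\begin{lem}\label{lem:separation}
There are continuous functions $H_s$ from $\Omega$ to the self-adjoint $J_s\times J_s$ matrices such that
\[
q_\omega(v)\defeq\sum_s\Big(\langle H_s(\omega)a^s,a^s\rangle-\langle H_s(s^{-1}\omega)b^s,b^s\rangle\Big)
\]
is strictly positive on the compact set
\[
\Sigma\defeq\{(\omega,v)\in\Omega\times\CC^n\colon\norm v=1,\ p(\omega)v=v,\ C(\omega)v=0\}.
\]
\end{lem}
\begin{proof}
Suppose not. Then $\Sigma\neq\emptyset$. As the $H_s$ vary, the functions $(\omega,v)\mapsto q_\omega(v)$ form a real vector space which misses the open cone of strictly positive functions in $C(\Sigma,\mathbb R)$. By the Hahn--Banach theorem, some probability measure $\nu$ on $\Sigma$ annihilates all of them.

Let $\pi_0$ be the representation of $C(\Omega)$ on $\HH_0=L^2(\Sigma,\nu)$ by multiplication. The coordinate functions form a unit vector $v\in\HH_0^n$ with $\pi_0(p)v=v$ and $\pi_0(C)v=0$. Every matrix function is a complex linear combination of self-adjoint ones, so the choice of $\nu$ gives
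\[
\langle\pi_0(\varphi)a_t,a_{t'}\rangle=\langle\pi_0(s\cdot\varphi)b_t,b_{t'}\rangle
\qquad\text{for }\varphi\in C(\Omega)\text{ and }t,t'\in J_s.
\]
Let $\mathcal K_s$ and $\mathcal L_s$ be the $\pi_0$-invariant subspaces generated by the entries of $a^s$ and $b^s$, respectively; they are zero if $J_s=\emptyset$. By the last equation, there is a unitary $W_s\colon\mathcal K_s\to\mathcal L_s$ with $W_s\pi_0(\varphi)a_t=\pi_0(s\cdot\varphi)b_t$.

We extend these unitaries to a larger space. For a representation $\sigma$ of $C(\Omega)$, write $\sigma^g(\varphi)=\sigma(g\cdot\varphi)$. Let $\rho$ be the direct sum of countably infinitely many copies of each $\pi_0^g$, for $g\in\Finf$. Then $\rho^s\cong\rho$. Moreover, $\rho$ is equivalent to its own infinite multiple, so $\sigma\oplus\rho\cong\rho$ for every subrepresentation $\sigma$ of $\rho$. Put $\pi=\pi_0\oplus\rho$. The restriction of $\pi$ to $\mathcal K_s^\perp$ and the restriction of $\pi^s$ to $\mathcal L_s^\perp$ are both equivalent to $\rho$. Therefore $W_s$ extends to a unitary $U_s$ on the space of $\pi$ with $U_s\pi(\varphi)U_s^*=\pi(s\cdot\varphi)$.

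As the group is free, $\pi$ and the $U_s$ define a representation of $A$. In this representation $Cv=0$ and $b_t=U_{s_t}a_t$ for all $t\in J$. Thus $\Lambda v=0$, which contradicts the left invertibility of $\Lambda$.
\end{proof}

\subsection{From quadratic forms to equidecompositions}

Call a self-adjoint matrix \emph{nondegenerate} if all its lower right square corners are invertible. Such matrices are dense among the self-adjoint ones. By completing squares, starting from the last variable, a nondegenerate matrix can be written as $R^*DR$, where $R$ is invertible and lower triangular and $D$ is diagonal with entries $\pm1$.

The conclusion of Lemma~\ref{lem:separation} survives small uniform perturbations of the $H_s$. As $\Omega$ is zero-dimensional, we may take each $H_s$ to be locally constant with nondegenerate values. Then
\[
H_s=R_s^*\,\diag\big(1_{P_t}-1_{\Omega\setminus P_t}\big)_{t\in J_s}\,R_s,
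\]
where the $P_t$ are clopen sets and $R_s$ is locally constant, invertible and lower triangular. Define
\[
(a_t')_{t\in J_s}\defeq R_sa^s,\qquad(b_t')_{t\in J_s}\defeq(s\cdot R_s)b^s,\qquad Q_t\defeq\Omega\setminus s_tP_t.
\]
With this notation,
\begin{equation}\label{eq:diagonal}
q(v)=\sum_{t\in J}\Big(|1_{P_t}a_t'|^2+|1_{Q_t}b_t'|^2-|1_{\Omega\setminus P_t}a_t'|^2-|1_{\Omega\setminus Q_t}b_t'|^2\Big).
\end{equation}
Consider the following matrix $\Theta$ over $C(\Omega)$, which acts on the range of $p$:
\[
\Theta v\defeq\big(Cv,\,(1_{P_t}a_t')_{t\in J},\,(1_{Q_t}b_t')_{t\in J}\big).
\]
It takes values in the range of $p'\defeq p_f\oplus\diag(1_{P_t})_{t\in J}\oplus\diag(1_{Q_t})_{t\in J}$. For $N\leq k\leq n$, set
\[
f_k\defeq f+\sum_{t>k}\big(1_{P_t}+1_{Q_t}-1\big)\in C(\Omega,\mathbb Z).
\]

\begin{lem}\label{lem:moves}
We have $e\leq f_N$ pointwise, and $[f_N]=[f]$.
\end{lem}
\begin{proof}
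If $v\in p(\omega)\CC^n$ and $\Theta(\omega)v=0$, then $C(\omega)v=0$, and $q_\omega(v)\leq0$ by \eqref{eq:diagonal}. Lemma~\ref{lem:separation} gives $v=0$. So $\Theta(\omega)$ is injective for every $\omega$, and comparing dimensions yields
\begin{equation}\label{eq:ranks}
e+(n-N)\leq f+\sum_{t\in J}\big(1_{P_t}+1_{Q_t}\big).
\end{equation}
This is the inequality $e\leq f_N$.

Now fix $k\in J$, and restrict $\Theta(\omega)$ to the subspace $v_1=\dots=v_{k-1}=0$, which has dimension $n-k+1$. On this subspace $a_t=b_t=0$ for $t<k$. Moreover, $a_k=0$ if $\epsilon_k=1$, and $b_k=0$ if $\epsilon_k=-1$. Since the $R_s$ are lower triangular, the same holds for the primed variables.

If $\epsilon_k=1$, injectivity therefore gives
\[
n-k+1\leq f+1_{Q_k}+\sum_{t>k}\big(1_{P_t}+1_{Q_t}\big),
\]
that is, $f_k\geq1_{s_kP_k}$. Hence $f_{k-1}=(f_k-1_{s_kP_k})+1_{P_k}$ is nonnegative and equidecomposable with $f_k$.

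If $\epsilon_k=-1$, the same count with $P_k$ in place of $Q_k$ gives $f_k\geq1_{\Omega\setminus P_k}$. Since $Q_k=s_k(\Omega\setminus P_k)$, the function $f_{k-1}=(f_k-1_{\Omega\setminus P_k})+1_{Q_k}$ is again nonnegative and equidecomposable with $f_k$. As $f_n=f$, we conclude that $[f_N]=[f]$.
\end{proof}

\begin{lem}\label{lem:homotopy}
If $y$ is invertible, then $e=f_N$.
\end{lem}
\begin{proof}
For $r\in[0,1]$, define a matrix $\Lambda_r=p'\Lambda_rp$ over $A$ by
\[
\Lambda_rv\defeq\Big(Cv,\ \big(1_{P_t}(a_t'-ru_{s_t}^*b_t')\big)_{t\in J},\ \big(1_{Q_t}(b_t'-ru_{s_t}a_t')\big)_{t\in J}\Big).
\]
Then $\Lambda_0=\Theta$. We will use the relations
\begin{equation}\label{eq:cov}
1_{P_t}u_{s_t}^*=u_{s_t}^*1_{\Omega\setminus Q_t}\qquad\text{and}\qquad1_{Q_t}u_{s_t}=u_{s_t}1_{\Omega\setminus P_t}.
\end{equation}
By covariance, $(b_t'-u_sa_t')_{t\in J_s}=(s\cdot R_s)(b^s-u_sa^s)$. By \eqref{eq:cov}, the map $x\mapsto(-1_{P_t}u_{s_t}^*x,\,1_{Q_t}x)$ is an isomorphism from $A$ onto $1_{P_t}A\oplus1_{Q_t}A$. So $\Lambda_1$ is the composition of $\Lambda$ with an isomorphism, and it is invertible.

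We claim that $\Lambda_r^*\Lambda_r$ is invertible in $pM_n(A)p$ for every $r$. Consider the compact set of pairs $(\omega,v)$ with $v$ a unit vector in $p(\omega)\CC^n$. By Lemma~\ref{lem:separation}, the open subsets $\{q_\omega(v)+\kappa\norm{C(\omega)v}^2>0\}$ cover it as $\kappa$ increases. Viewing $q$ as a self-adjoint element of $M_n(C(\Omega))$, we thus find $\kappa,\varepsilon>0$ with
\begin{equation}\label{eq:finsler}
p(q+\kappa C^*C)p\geq\varepsilon p.
\end{equation}
If the claim fails for some $r$, a state of $pM_n(A)p$ vanishes on $\Lambda_r^*\Lambda_r$. The GNS construction then gives a representation of $A$ on a space $\HH$ and a unit vector $v=pv\in\HH^n$ with $\Lambda_rv=0$. In particular $Cv=0$, and \eqref{eq:cov} shows that
\[
\norm{1_{P_t}a_t'}=r\norm{1_{\Omega\setminus Q_t}b_t'}\qquad\text{and}\qquad\norm{1_{Q_t}b_t'}=r\norm{1_{\Omega\setminus P_t}a_t'}.
\]
Equation \eqref{eq:diagonal} is an identity between matrices over $C(\Omega)$, so it gives $\langle qv,v\rangle\leq0$. This contradicts \eqref{eq:finsler} and proves the claim.

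It follows that $r\mapsto p'-\Lambda_r(\Lambda_r^*\Lambda_r)^{-1}\Lambda_r^*$ is a continuous path of projections. It vanishes at $r=1$, and hence at $r=0$. So $\Theta(\Theta^*\Theta)^{-1}\Theta^*=p'$. All the matrices in this equation have entries in the $\cs$-subalgebra $C(\Omega)$. Therefore every $\Theta(\omega)$ maps onto the range of $p'(\omega)$, and equality holds in \eqref{eq:ranks}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cp}]
Lemma~\ref{lem:moves} gives $[e]+[f_N-e]=[f]$. If $y$ is invertible, then $f_N-e=0$ by Lemma~\ref{lem:homotopy}.
\end{proof}

\section{Systems of subspaces}\label{sec:systems}

We now pass from the crossed product to Hilbert spaces. A $*$-representation is of no use here, since it would lead to a von Neumann algebra, where comparison of projections has none of the defects we want to keep. We use a Hilbert space that lies inside $A$ instead.

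\begin{defn}
A \emph{system} $\E=(E;E_1,E_2,\dots)$ is a separable Hilbert space $E$ together with a sequence of subspaces. A \emph{morphism} $\E\to\E'$ is an operator $S\colon E\to E'$ with $S(E_j)\subseteq E_j'$ for all $j\geq1$. Systems form an additive category.
\end{defn}

Let $A_0\subseteq A$ be the algebra generated by the $u_g$ and the locally constant functions. It is generated, as a unital algebra, by a sequence $x_1,x_2,\dots$, which we rescale so that $\sum_j\norm{x_j}^2<1$.

\begin{lem}\label{lem:K}
There is a separable Hilbert space $K$ with $A_0\subseteq K\subseteq A$ such that $A_0$ is dense in $K$, the inclusion $K\to A$ is continuous, and left and right multiplication by any element of $A_0$ are operators on $K$.
\end{lem}
\begin{proof}
Let $W$ be the set of finite words in the positive integers. For $w=j_1\cdots j_k\in W$, put $x_w=x_{j_1}\cdots x_{j_k}$, the empty product being $1$. Then
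\[
\sum_{w\in W}\norm{x_w}^2\leq\sum_{k\geq0}\Big(\sum_j\norm{x_j}^2\Big)^k<\infty.
\]
So $\delta_w\mapsto x_w$ defines an operator $\ell^2(W)\to A$. Let $K$ be its range, with the quotient norm. The isometries $\delta_w\mapsto\delta_{jw}$ and $\delta_w\mapsto\delta_{wj}$ preserve the kernel. They induce left and right multiplication by $x_j$ on $K$, which are therefore contractions. The remaining assertions are immediate.
\end{proof}

\begin{thm}\label{thm:systems}
Every countable cone is realised by systems.
\end{thm}
\begin{proof}
By Proposition~\ref{prop:action}, it is enough to realise $S(\Finf\ltimes\Omega)$. For a projection $p\in M_N(A_0)$, let $K_p=pK^N$. This is a subspace of $K^N$ in which $pA_0^N$ is dense. Let $\E(p)$ be the system on $K_p\oplus K_p$ whose subspaces are $K_p\oplus0$, $0\oplus K_p$, the diagonal, and the graphs $\{(\xi,\xi x_j)\colon\xi\in K_p\}$ for $j\geq1$.

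Let $q$ be another projection over $A_0$. The first three subspaces force a morphism $\E(p)\to\E(q)$ to have the form $T\oplus T$. The graphs are preserved exactly when $T\colon K_p\to K_q$ is a map of right $A_0$-modules. In particular, left multiplication by a matrix $y=qyp$ over $A_0$ defines a morphism.

Conversely, let $T$ be such a module map, and let $y$ be the matrix over $A$ obtained by applying $T$ to each column of $p$. Then $T\xi=y\xi$ for $\xi\in pA_0^N$. Since $K\to A$ is continuous, this holds for all $\xi\in K_p$. Taking the columns of $p$ for $\xi$ shows that $y=qyp$. If $T'\colon K_q\to K_p$ has matrix $y'$ and $T'T=\id$, the same choice of $\xi$ shows that $y'y=p$. By Theorem~\ref{thm:cp}, we have $[e]\leq[f]$ whenever $\E(p_e)$ is a retract of $\E(p_f)$, and $[e]=[f]$ whenever these systems are isomorphic.

It remains to check additivity. Two locally constant projections with the same rank function are related by a locally constant invertible matrix, so their systems are isomorphic. Hence
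\[
\E(p_e)\oplus\E(p_f)\cong\E(p_e\oplus p_f)\cong\E(p_{e+f}).
\]
Finally, suppose that $e=\sum_i1_{U_i}$ and $f=\sum_i1_{g_iU_i}$. The matrix $\diag(u_{g_i}1_{U_i})$ and its adjoint give mutually inverse morphisms between the systems of $\diag(1_{U_i})$ and $\diag(1_{g_iU_i})$. So $\E(p_e)\cong\E(p_f)$. Choosing one function in each class, we obtain a realisation.
\end{proof}

\section{Banach spaces with prescribed direct sums}

Our next aim is a functor from systems to Banach spaces which admits symbols. Tensoring with $Z$ will give each operator a symbol between the underlying Hilbert spaces. To make the symbol respect the subspaces, we attach a different part of the basis of $Z$ to each of them.

\subsection{Generic partitions}

Write $Y\lesssim Y'$ if a subspace of finite codimension in $Y$ embeds isomorphically into $Y'$. This relation is transitive, and it is not affected by finite-dimensional changes to either space. If $Y$ is hereditarily indecomposable and $Y'\subseteq Y$ has infinite codimension, then $Y\not\lesssim Y'$. Otherwise $Y$ would embed into the sum of $Y'$ and a finite-dimensional subspace of $Y$, contradicting Theorem~\ref{thm:HI}(\ref{HI3}).

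We identify ordered partitions of $\N$ with the functions that assign to each number the index of its part. In this way they carry the product topology.

\begin{prop}\label{prop:generic}
A generic partition $(N_0,N_1,N_2,\dots)\in\N^\N$ consists of infinite sets and satisfies
\[
Z[N_0\cup N_j]\not\lesssim Z[\N\setminus N_j]\qquad\text{for all }j\geq1.
\]
\end{prop}
\begin{proof}
Let $\mathcal E\subseteq3^\N$ be the set of partitions $(I_0,I_1,I_2)$ with $Z[I_0\cup I_1]\lesssim Z[I_0\cup I_2]$. Any two subspaces of the same finite codimension in a Banach space are isomorphic. So a partition belongs to $\mathcal E$ exactly when there are $m\in\N$ and vectors $y_n\in Z[I_0\cup I_2]$ such that the sequences $(y_n)$ and $(z_n)$, indexed by the $n\geq m$ in $I_0\cup I_1$, are equivalent. This is a Borel condition on the partition, $m$ and $(y_n)\in Z^\N$. Hence $\mathcal E$ is analytic, and so it has the Baire property. It is also invariant under changing finitely many coordinates. By the topological zero--one law \cite[Theorem 8.47]{Kec}, it is meagre or comeagre.

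A surjection between countable sets of indices induces a continuous open map between the spaces of partitions, and preimages of meagre sets under such a map are meagre. Also, all parts of a generic partition are infinite. If $\mathcal E$ were comeagre, there would thus be a partition $(I_0,I_1,I_2,I_3)$ into infinite sets such that both $(I_0,I_1\cup I_3,I_2)$ and $(I_0,I_2\cup I_3,I_1)$ lie in $\mathcal E$. Then
\[
Z[I_0\cup I_1\cup I_3]\lesssim Z[I_0\cup I_2]\subseteq Z[I_0\cup I_2\cup I_3]\lesssim Z[I_0\cup I_1].
\]
This is impossible, because the last space has infinite codimension in the first. So $\mathcal E$ is meagre. For each $j\geq1$, the partitions $(N_i)_i$ with $(N_0,N_j,\N\setminus(N_0\cup N_j))\in\mathcal E$ therefore form a meagre set, and the result follows.
\end{proof}

\subsection{Symbols of operators}

Fix a partition as in Proposition~\ref{prop:generic}. For a system $\E$, define
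\[
X(\E)\defeq\overline{\operatorname{span}}\Big(\big(E\otimes Z[N_0]\big)\cup\bigcup_{j\geq1}\big(E_j\otimes Z[N_j]\big)\Big)\subseteq E\otimes_\gamma Z.
\]
This space is separable and uniformly convex. A morphism $S\colon\E\to\E'$ induces the operator $S\otimes1\colon X(\E)\to X(\E')$, so $X$ is an additive functor.

\begin{lem}\label{lem:vector}
Let $Y\subseteq Z$ be an infinite-dimensional subspace, and let $S\colon Y\to E\otimes_\gamma Z$ be an operator. There is a unique $e\in E$ such that $y\mapsto Sy-e\otimes y$ is strictly singular. Moreover, $\norm e\leq\norm S$.
\end{lem}
\begin{proof}
Uniqueness holds because $y\mapsto e\otimes y$ is a multiple of an isometry. Let $(e_i)$ be an orthonormal basis of $E$ with coordinate functionals $\varphi_i$, and let $\Pi_k$ be the projection onto the span of its first $k$ vectors. By Theorem~\ref{thm:HI}(\ref{HI2}), there are scalars $\lambda_i$ such that each map $y\mapsto(\varphi_i\otimes1)Sy-\lambda_iy$ is strictly singular. Hence
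\[
y\mapsto(\Pi_k\otimes1)Sy-\Big(\sum_{i\leq k}\lambda_ie_i\Big)\otimes y
\]
is strictly singular, and so it is arbitrarily small on some unit vectors. This gives $\sum_{i\leq k}|\lambda_i|^2\leq\norm S^2$ for all $k$. Put $e=\sum_i\lambda_ie_i$ and $Ry=Sy-e\otimes y$. Then $\norm e\leq\norm S$, and every $(\Pi_k\otimes1)R$ is strictly singular. If $E$ is finite-dimensional, we are done.

Otherwise, suppose that $R$ is bounded below on an infinite-dimensional subspace $Y'$. None of the operators $\Pi_k\otimes1$ is bounded below on $R(Y')$, and they converge strongly to the identity. So we can choose inductively unit vectors $w_l\in R(Y')$ and integers $0=k_0<k_1<\cdots$ such that the vectors
\[
w_l'\defeq\big((\Pi_{k_l}-\Pi_{k_{l-1}})\otimes1\big)w_l
\]
satisfy $\norm{w_l-w_l'}<10^{-l}$ for $l\geq1$. By \eqref{eq:ideal}, applied to diagonal operators, $(w_l')$ is a $1$-unconditional basic sequence. By the principle of small perturbations \cite[Proposition 1.a.9]{LT}, the sequence $(w_l)$ is equivalent to it. This is impossible, since $R(Y')$ is isomorphic to the hereditarily indecomposable space $Y'$.
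\end{proof}

\begin{prop}\label{prop:banach}
The functor $X$ admits symbols.
\end{prop}
\begin{proof}
Let $T\colon X(\E)\to X(\E')$ be an operator. For $e\in E$, Lemma~\ref{lem:vector} provides a unique vector $\widehat Te\in E'$ such that
\begin{equation}\label{eq:symbol}
T(e\otimes y)=\widehat Te\otimes y+Ry\qquad\text{for }y\in Z[N_0],
\end{equation}
with $R$ strictly singular. Uniqueness shows that $\widehat T$ is linear and that $\widehat{\id}=\id$, and the estimate in the lemma gives $\norm{\widehat T}\leq\norm T$. The operator $R$ takes values in $X(\E')$, because the other two terms in \eqref{eq:symbol} do. We can thus apply any operator $T'\colon X(\E')\to X(\E'')$ to this equation. As $T'R$ is strictly singular, we get $\widehat{T'T}=\widehat{T'}\,\widehat T$.

We still have to show that $\widehat T(E_j)\subseteq E_j'$. Let $e\in E_j$ and $Y=Z[N_0\cup N_j]$. Then $e\otimes Y\subseteq X(\E)$, so Lemma~\ref{lem:vector} applies to $y\mapsto T(e\otimes y)$ on $Y$. Restricting to $Z[N_0]$ shows that the resulting vector is again $\widehat Te$. Let $\varphi$ be a functional on $E'$ that vanishes on $E_j'$. By the definition of $X(\E')$, the operator $\varphi\otimes1$ maps it into $Z[\N\setminus N_j]$. So
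\[
y\mapsto(\varphi\otimes1)T(e\otimes y)
\]
maps $Y$ into $Z[\N\setminus N_j]$. As a map into $Z$, it is a strictly singular perturbation of $\varphi(\widehat Te)$ times the inclusion. If $\varphi(\widehat Te)\neq0$, it is bounded below on a subspace of finite codimension, and $Y\lesssim Z[\N\setminus N_j]$. This contradicts the choice of the partition. Hence $\varphi(\widehat Te)=0$ for all such $\varphi$, and $\widehat Te\in E_j'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:banach} and Corollary~\ref{cor:powers}]
The retracts of a Banach space are the spaces isomorphic to its complemented subspaces. The theorem thus follows from Theorem~\ref{thm:systems}, Proposition~\ref{prop:banach} and Lemma~\ref{lem:transfer}. For the corollary, take $M=C_{m,n}$ from Example~\ref{ex:cyclic} and $X=X_1$.
\end{proof}

The cones of Example~\ref{ex:late} show that the powers of two spaces can start to agree arbitrarily late.

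\begin{cor}
For each $k\geq2$, there are separable uniformly convex Banach spaces $X$ and $Y$ such that $X^i\cong Y^i$ for all $i\geq k$, while $X^i$ is not isomorphic to a complemented subspace of $Y^i$ for $1\leq i<k$.
\end{cor}

\begin{rmk}
Theorem~\ref{thm:banach} also holds over the real field, with `reflexive' in place of `uniformly convex'. In Section~\ref{sec:systems}, one takes real linear combinations and real-valued functions throughout; the matrices that arise still have entries in $A$, so Theorem~\ref{thm:cp} applies unchanged. In this section, Theorem~\ref{thm:HI}(\ref{HI2}) was needed only for the spaces $Z[I]$. The real Gowers--Maurey space is reflexive and hereditarily indecomposable, and it has that property for all block subspaces \cite{GM93,GM97}.
\end{rmk}

\section{Similarity of operators}

To prove Theorem~\ref{thm:operators}, we encode a system in a single operator. We work in the additive category whose objects are operators on separable Hilbert spaces and whose morphisms are intertwining operators. Its isomorphisms are the similarities. The role of the generic partition is now played by the boundary uniqueness of holomorphic functions.

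Fix pairwise disjoint nonempty open arcs $I_1,I_2,\dots$ of the unit circle, and let $D_j=\{r\zeta\colon0<r<1,\ \zeta\in I_j\}$ be the corresponding sectors of the unit disc $\DD$. Let $m$ denote area measure. For a system $\E$, let $\Pi_j$ be the orthogonal projection onto $E_j^\perp$, and let $\HH(\E)$ be the space of holomorphic functions $h\colon\DD\to E$ with
\[
\norm h^2\defeq\int_\DD\norm{h(z)}^2(1-|z|)\,dm(z)+\sum_{j\geq1}\int_{D_j}\norm{\Pi_jh(z)}^2\,dm(z)<\infty.
\]
Convergence in this norm implies locally uniform convergence. So $\HH(\E)$ is a Hilbert space with bounded point evaluations, and it contains the constant functions. It is a subspace of a separable direct sum of $L^2$-spaces, invariant under multiplication by $z$. Hence multiplication by $z$ on $\HH(\E)$ is a subnormal contraction, which we denote by $T(\E)$.

A morphism $S\colon\E\to\E'$ satisfies $\Pi_j'S=\Pi_j'S\Pi_j$. So $h\mapsto S\circ h$ is bounded, and it intertwines $T(\E)$ with $T(\E')$. In this way $T$ is an additive functor.

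\begin{prop}\label{prop:operators}
The functor $T$ admits symbols.
\end{prop}
\begin{proof}
Let $R\colon\HH(\E)\to\HH(\E')$ intertwine $T(\E)$ with $T(\E')$. For $w\in\DD$, define an operator $F(w)\colon E\to E'$ by $F(w)e=(Re)(w)$, where $e$ is viewed as a constant function. If $h\in\HH(\E)$, then $g=(h-h(w))/(z-w)$ also belongs to $\HH(\E)$, since it is bounded near $w$ and $1/(z-w)$ is bounded elsewhere. Applying $R$ to $h=h(w)+(z-w)g$ and evaluating at $w$ gives
\[
(Rh)(w)=F(w)h(w).
\]
Therefore $\widehat R\defeq F(0)$ respects compositions and identities.

It remains to prove that $\widehat R$ is a morphism. Fix $j\geq1$, a unit vector $e\in E_j$, and a closed arc $I\subseteq I_j$ of positive length. Choose $0<c<1/2$ such that $I$ has distance at least $2c$ from $\DD\setminus D_j$. Let $w=(1-\delta)\zeta$, where $\zeta\in I$ and $0<\delta<c$, and put
\[
h(z)=(1-\bar wz)^{-2}e.
\]
The $j$th integral in the sum defining $\norm h^2$ vanishes, and $|1-\bar wz|\geq c$ on all the other sectors. Moreover, $1-|z|\leq|1-\bar wz|=|w|\,|z-1/\bar w|$, and $1/\bar w$ has distance at least $\delta$ from $\DD$. Polar coordinates around $1/\bar w$ give
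\[
\norm h^2\leq\int_\DD|1-\bar wz|^{-3}\,dm(z)+\pi c^{-4}\leq16\pi\delta^{-1}+\pi c^{-4}.
\]
The disc of radius $\delta$ around $w$ lies in $D_j$. By the mean value inequality for the holomorphic function $\Pi_j'Rh$,
\[
(1-|w|^2)^{-4}\norm{\Pi_j'F(w)e}^2=\norm{\Pi_j'(Rh)(w)}^2\leq\frac{\norm R^2\norm h^2}{\pi\delta^2}.
\]
As $1-|w|^2\leq2\delta$, we obtain $\norm{\Pi_j'F(w)e}^2=O(\delta)$, uniformly in $\zeta\in I$. Thus the holomorphic function $w\mapsto\Pi_j'F(w)e$ extends continuously by zero to the interior of $I$. By the reflection principle, applied to its coordinates, it vanishes identically. In particular, $F(0)e\in E_j'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:operators}]
By Theorem~\ref{thm:systems}, Proposition~\ref{prop:operators} and Lemma~\ref{lem:transfer}, the cone $M$ is realised by subnormal contractions $T_a$. This gives (1) and (2). It also gives (3), since $T_a$ is a retract of any operator similar to $T_a\oplus T$.
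\end{proof}

Taking $M=C_{1,3}$, $S=T_1$ and $T=T_2$, we answer Question~\ref{qst:kaplansky} and Kaplansky's first test problem for similarity with one pair of operators.

\begin{cor}
There are subnormal operators $S$ and $T$ which are not similar, although $S\oplus S$ is similar to $T\oplus T$, the operator $T$ is similar to $S\oplus S$, and the operator $S$ is similar to $T\oplus S$.
\end{cor}

\end{document}
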